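\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}

\newcommand{\BA}{\mathbb A}\newcommand{\BH}{\mathbb H}
\newcommand{\BN}{\mathbb N}\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}\newcommand{\BW}{\mathbb W}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\D}{\partial}\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ker}{Ker}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\begin{document}

\title[3-manifold groups of diffeomorphisms of the interval]{Hyperbolic 3-manifold groups of diffeomorphisms of the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed hyperbolic 3-manifold has a finite cover whose fundamental group acts faithfully on $[0,1]$ by $C^\infty$-diffeomorphisms. The action has no global fixed point in $(0,1)$ and can be taken arbitrarily close to the trivial one.
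\end{abstract}

\maketitle

\section{Introduction}

This paper is about smooth actions of 3-manifold groups on the compact interval. As in \cite{MS}, we write $\Diff([0,1])$ for the group of those $C^\infty$-diffeomorphisms of $\BR$ that fix every point outside $(0,1)$.

Marquis and Souto \cite{MS} found surface groups in $\Diff([0,1])$ with no global fixed point in $(0,1)$. Their construction relies on compactly supported cohomology classes in infinite covers. Such classes are plentiful in dimension 2 and scarce in dimension 3, and this led them to ask whether groups like that of a fibered hyperbolic 3-manifold can occur in $\Diff([0,1])$. We show that, up to finite index, all closed hyperbolic 3-manifold groups do.

\begin{sat}\label{main}
Every closed hyperbolic 3-manifold has a finite cover $M$ such that $\pi_1(M)$ is isomorphic to a subgroup of $\Diff([0,1])$. The action can be chosen arbitrarily $C^\infty$-close to the trivial one, and so that some element has no fixed point in $(0,1)$.
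\end{sat}

Identifying $0$ with $1$, we also get faithful smooth actions on the circle. The finite cover in Theorem \ref{main} cannot be avoided. By Thurston's stability theorem \cite{Th}, the group of a rational homology sphere has no non-trivial homomorphism to $\Diff([0,1])$. By \cite{BKKT}, a fibered manifold whose monodromy is hyperbolic on homology has no faithful action near the trivial one. We do not decide whether a fibered manifold with $H_1=\BZ$, the example singled out in \cite{MS}, can act faithfully before passing to a cover. Unlike \cite{MS}, we also make no claim about point stabilisers.

Suspending the action gives a statement about foliations:

\begin{kor}
For $M$ as in Theorem \ref{main}, the product foliation of $M\times\BR$ has arbitrarily small smooth perturbations, supported in $M\times[0,1]$, with injective holonomy representation and with no compact leaf in $M\times(0,1)$.\qed
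\end{kor}

Let us compare Theorem \ref{main} with what is in the literature. By the work of Agol and Wise \cite{Ag,Wi}, the groups in question virtually embed in right-angled Artin groups. Hence they virtually act faithfully by $C^\infty$-diffeomorphisms of the \emph{line} \cite{BKK1}. They are also virtually residually torsion-free nilpotent, so they virtually act faithfully on $[0,1]$ in class $C^1$; see \cite{FF,BKKT}. As pointed out in \cite{BKKT}, neither argument reaches class $C^2$ on a compact one-manifold, where nilpotent groups of orientation preserving diffeomorphisms are abelian and most right-angled Artin groups have no faithful action \cite{BKK2,KK}. Some special hyperbolic 3-manifold groups embed in $\mathrm{PSL}_2(\BR)$ and so act on the circle \cite{Ca}. In the other direction, no closed hyperbolic 3-manifold group acts faithfully on the circle by piecewise linear maps \cite{DEKK}.

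Theorem \ref{main} will follow from an algebraic statement. Let $W_0$ be the trivial group and $W_{n+1}=W_n\wr\BZ$; all our wreath products are restricted. We call a group $G$ \emph{residually wreath} if each non-trivial element survives under a homomorphism to some $W_n$. We add \emph{over $\phi$}, for an epimorphism $\phi:G\to\BZ$, if these homomorphisms can be chosen so that their composition with the projection $W_n=W_{n-1}\wr\BZ\to\BZ$ is $\phi$.

\begin{sat}\label{main-alg}
Every closed hyperbolic 3-manifold has a finite cover whose fundamental group is residually wreath over some epimorphism to $\BZ$.
\end{sat}

In particular these groups are virtually residually Thompson's group $F$, since $F$ contains every $W_n$.

Here is the idea of the proof. We construct a finite cover $M$ and a homomorphism from $\pi_1(M)$ onto a free product $Q$ of surface groups and free groups, which is injective on the lifts of a certain quasi-Fuchsian surface. The kernel is then a free product of subgroups of convex cocompact groups, and we treat those first. So there are many flat bundles over the $Q$-cover of $M$. As in \cite{MS}, only the compactly supported ones are of use, and the whole difficulty is to cut a flat bundle off. Two facts make this possible:
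\begin{itemize}
\item a suitable union of the groups $W_n$ has no homology in degrees 1 and 2, in a uniform sense, and
\item in suitable finite covers of an acylindrical manifold, a homomorphism from one boundary component to the commutator subgroup of a free group extends inwards while killing all other boundary components.
\end{itemize}

Section \ref{sec-wreath} contains what we need about wreath products. In section \ref{sec-main} we deduce both theorems from two key steps, Propositions \ref{key1} and \ref{key2}. Section \ref{sec-review} reviews special groups and Dehn fillings and draws two consequences, which are used to prove the key steps in section \ref{sec-key}.

\section{Wreath products and compactly supported bundles}\label{sec-wreath}

The group $W_n$ acts naturally on $\BZ^n$, and $W_{m+n}$ is the permutational wreath product $W_m\wr_{\BZ^n}W_n$. Our first two lemmas are algebraic versions of the construction in \cite{MS}. The first one shows that Theorem \ref{main-alg} implies Theorem \ref{main}.

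\begin{lem}\label{lem-smooth}
Let $G$ be finitely generated and residually wreath over $\phi$. Then there are injective homomorphisms $G\to\Diff([0,1])$, arbitrarily close to the trivial one, for which elements outside $\Ker\phi$ have no fixed point in $(0,1)$.
\end{lem}

\begin{proof}
Each $W_n$ acts faithfully with compact support in any given open interval, in such a way that a given finite subset is as close to the identity as we like. Indeed, let the top $\BZ$ act by a small diffeomorphism, choose an interval with pairwise disjoint translates, and let $W_{n-1}$ act there by induction. The given finite subset involves only finitely many of the translates.

Now fix $t\in\Diff([0,1])$ close to the identity with $t(x)>x$ on $(0,1)$, and disjoint open intervals $J_1,J_2,\dots$ in a fundamental interval of $t$. Choose homomorphisms $g\mapsto(b_j(g),\phi(g))\in W_{n_j}\wr\BZ$ whose kernels intersect trivially. Let $W_{n_j}$ act on $J_j$, so that $b_j(g)$ becomes a diffeomorphism supported in finitely many $t$-translates of $J_j$. Given $k$ and $\varepsilon$, we can arrange that $\Vert b_j(s)-\Id\Vert_{C^{j+k}}\le2^{-j}\varepsilon$ for all $s$ in a finite generating set. Then $g\mapsto\big(\prod_jb_j(g)\big)t^{\phi(g)}$ is the required action.
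\end{proof}

Recall that a group is fully residually free if every finite subset is mapped injectively by some homomorphism to a free group. Closed orientable hyperbolic surface groups have this property \cite{Ba}, and it passes to free products.

\begin{lem}\label{lem-top}
Let $Q=Q_0*\BZ$ with $Q_0$ finitely generated and fully residually free. Let $G$ be finitely presented, let $\rho:G\to W_m\wr Q$ be a homomorphism, and let $\phi$ be the composition $G\to Q\to\BZ$. If $\rho(g)\ne1$, then $g$ survives under a homomorphism $G\to W_{m+n}$ over $\phi$, for some $n$. In particular, free groups are residually wreath.
\end{lem}

\begin{proof}
We claim that for every finite $T\subset Q$ there is a homomorphism $Q\to W_n$, over the projection $Q\to\BZ$, such that the orbit map $Q\to\BZ^n$ of the origin is injective on $T$. We may assume that $Q$ is the fundamental group of a rose $X_0$, and that the projection is dual to a petal. Consider towers of infinite cyclic covers $X_{i+1}\to X_i$, each dual to one non-separating edge, starting with that petal. The vertex set of $X_i$ is $\BZ^i$, and the monodromy lies in $\BZ\wr_{\BZ^{i-1}}W_{i-1}=W_i$. Let $D$ be a large ball in the universal cover. As long as the image of $D$ in $X_i$ contains a cycle, take the next edge in this cycle. The image then does not lift, so the image of $D$ in $X_{i+1}$ has more cells. Eventually the image is a tree, and then $D$ embeds. This proves the claim.

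The base component of $\rho(w)$, for a word $w$ in the generators of $G$, is a pointwise product of translates of finitely supported functions $Q\to W_m$ attached to the generators. Let $T$ contain $1$, the image of $g$ in $Q$, and the supports of all translates that occur for the relators of $G$ and for a word representing $g$. Transporting the functions by the orbit map defines a homomorphism $G\to W_m\wr_{\BZ^n}W_n$ under which $g$ survives.
\end{proof}

Next we build our target group. The proof uses commuting conjugates, in the spirit of Mather \cite{Mat} and of Burago, Ivanov and Polterovich \cite{BIP}.

\begin{prop}\label{prop-target}
There is an increasing union $\BW$ of groups isomorphic to $W_{n_k}$, with $n_k\to\infty$, such that every element of $\BW$ is a product of two commutators, and such that the unrestricted product $\BA=\BW^\BN$ satisfies $H_2(\BA;\BZ)=0$.
\end{prop}

\begin{proof}
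We first show by induction that each $W_n$ has an embedding $j:W_n\to W_m$ which is zero on $H_1$ and $H_2$. Given $j$, consider the induced embedding $W_{n+1}\to W_{m+1}$. Let $B=\bigoplus_\BZ W_n$ and let $t$ generate the top $\BZ$. As $t-1$ is injective on $H_1(B)$, the Wang sequence shows that $H_2(B)\to H_2(W_{n+1})$ is onto. By the K\"unneth formula, the induced embedding therefore kills $H_2$, and its image in $H_1$ is generated by $t$. Let $\tau:W_{m+1}\to\BZ$ be the projection, and compose with
$$W_{m+1}\to W_{m+1}\times W_{m+1}\subset W_{m+2},\qquad g\mapsto(g,t^{-\tau(g)}).$$
This sends $t$ to a commutator and completes the induction.

If $g=[a_1,b_1]\cdots[a_k,b_k]\in W_m$, then $g$ is a product of two commutators in $W_m\wr\BZ$ \cite{BIP}. Indeed, $(1,[a_1,b_1],\dots,[a_k,b_k])$ is a commutator, and $(g^{-1},[a_1,b_1],\dots,[a_k,b_k])$ is a commutator with $t$ because its entries multiply to $1$. Let $\BW$ be a direct limit of maps of the form $W_n\xrightarrow{j}W_m\subset W_m\wr\BZ$. Then $H_2(\BW)=0$, and there are maps $\alpha_1,\dots,\alpha_4:\BW\to\BW$ fixing $1$ with
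$$w=[\alpha_1w,\alpha_2w][\alpha_3w,\alpha_4w].$$
Moreover, every finitely generated $L\subset\BW$ is \emph{displaced} by some $t\in\BW$, meaning that the groups $t^kLt^{-k}$, $k\in\BZ$, commute with each other.

The group $\BA$ is perfect, so it has a universal central extension, with kernel $H_2(\BA)$. Write $\{x,y\}$ for the commutator of lifts of $x,y\in\BA$. Let $z$ be a 2-cycle in the bar complex of $\BA$, and write its $i$-th coordinate as $z_i=\D b_i$. Let $E_i\subset\BW$ be a finite set containing $1$, the $i$-th coordinates of the edges of the simplices of $z$, and the edges of the simplices of $b_i$. Choose $t_i$ displacing the group generated by all $\alpha_k(E_i)$ and $\alpha_l\alpha_k(E_i)$.

A \emph{$d$-configuration} is a sequence $(\xi_i)$, where $\xi_i$ assigns to each integer a $d$-simplex with edges in $E_i$, and all but finitely many of these simplices are trivial. A 1-configuration $u$ defines $\bar u\in\BA$ by $\bar u_i=\prod_kt_i^ku_i(k)t_i^{-k}$. We define $\overline{\alpha_ku}$ in the same way, and get a lift
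$$s(u)=\{\overline{\alpha_1u},\overline{\alpha_2u}\}\{\overline{\alpha_3u},\overline{\alpha_4u}\}$$
of $\bar u$. Suppose that $u$ and $v$ have disjoint supports for every $i$. Then $\overline{\alpha_ku}$ is a product of commutators of elements centralising $\overline{\alpha_lv}$, so the lifts of these two elements commute. Hence $s(uv)=s(u)s(v)=s(v)s(u)$. For a 2-configuration $\xi=(u,v)$ put
$$\omega(\xi)=s(u)s(v)s(uv)^{-1}\in H_2(\BA).$$
By what we just saw, $\omega$ is additive under unions with disjoint supports. It does not change if each $\xi_i$ is shifted by some $N_i$, since this amounts to conjugating by $(t_i^{N_i})$.

\medskip\noindent{\bf Fact.} \emph{The value $\omega(\xi)$ depends only on the sequence of chains $\sum_k\xi_i(k)$, in which trivial simplices are ignored.}\medskip

Suppose first that the non-trivial entries of $\xi_i$ occupy distinct positions modulo $N_i$, and that $\xi_i'$ is obtained by moving each of them to the right by some multiple of $N_i$. Let $\eta_i$ contain a copy of each entry at every position of its residue class from the initial one, included, to the final one, excluded. Then $\eta\sqcup\xi'$ is the disjoint union of $\xi$ and the shift of $\eta$ by $(N_i)$. So $\omega(\xi)=\omega(\xi')$. Now let $\xi$ and $\xi'$ have the same entries in arbitrary positions, and take $N_i$ large. By the Chinese remainder theorem, both can be moved to a common configuration, the first by multiples of $N_i$ and the second by multiples of $N_i+1$. This proves the fact.

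Thus $\omega$ extends to a homomorphism on the group of sequences of 2-chains with edges in the sets $E_i$. Lay out the positive and negative parts of $(b_i)$ as two 3-configurations. The cocycle identity for each of them gives $\omega((z_i))=\omega((\D b_i))=0$. On the other hand, placing each simplex of $z$ at position $0$ shows that $\omega((z_i))$ is the value on $z$ of a cocycle defining the universal central extension. That value is $\pm[z]$, so $[z]=0$.
\end{proof}

From now on a \emph{bundle} is a principal bundle with discrete structure group, which is $\BW$ unless we say that it is $\BA$. Since all elements of both groups are products of two commutators, we have:
\begin{itemize}
\item[($*$)] Every bundle over the boundary of a compact connected oriented surface of genus at least $2$ extends over the surface.
\end{itemize}

We call a vertex space of a graph of spaces \emph{absorbing} if every bundle over any one of its edge spaces extends to a bundle over the vertex space which is trivial over all its other edge spaces. We say that a space \emph{has cut-offs} if, for every bundle and every compact set, there is a second bundle which is isomorphic to the first over this set and is trivial outside some larger compact set.

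\begin{lem}\label{lem-cut}
Let $X$ be a finite graph of finite complexes with $\pi_1$-injective edge spaces. Suppose that the underlying graph $\Delta$ is bipartite, with black and white vertices, and is not a tree. Suppose further that
\begin{enumerate}
\item every white space is absorbing, and
\item for every black space $Z$ there is an epimorphism $\pi_1(Z)\to Q_Z$ to a fully residually free group, which kills the edge groups, and whose associated cover has cut-offs.
\end{enumerate}
Let $Q=(*_ZQ_Z)*\pi_1(\Delta)$ and let $K$ be the kernel of the natural map $\pi_1(X)\to Q$. If $K$ is residually wreath, then $\pi_1(X)$ is residually wreath over some epimorphism to $\BZ$.
\end{lem}

\begin{proof}
Write $Q=Q_0*\BZ$. By Lemma \ref{lem-top} it suffices to find, for $g\in K\setminus\{1\}$, a lift $\pi_1(X)\to\BW\wr Q$ of the natural map under which $g$ survives. Note that such a lift takes values in some $W_m\wr Q$, as $\pi_1(X)$ is finitely generated.

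Let $X_K$ be the cover with fundamental group $K$. Since $K$ is generated by elements conjugate into vertex groups, $X_K$ is a tree of spaces. Its white pieces and edge spaces are copies of those of $X$, and its black pieces are the covers from (2). Represent $g$ by a loop in $X_K$, and take a bundle with non-trivial holonomy along it.

Let $X'$ be the union of the finitely many pieces met by the loop and of the black pieces adjacent to those. Cut the bundle off in each black piece of $X'$, without changing it over the loop or over the white pieces of $X'$. Every piece adjacent to $X'$ is white and, because we are in a tree, is attached along a single edge space. All but finitely many of these edge spaces lie in the region where the bundle has been trivialised. Use (1) to extend the bundle over the white pieces behind the remaining ones, and extend it trivially everywhere else.

The resulting bundle over $X_K$ is trivial outside a compact set. Each loop in $X$ has only finitely many lifts meeting this set. Hence the monodromy of the total space, viewed as a cover of $X$, lies in the restricted wreath product $\BW\wr Q$. It does not kill $g$.
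\end{proof}

\section{Proof of the main theorem assuming the key steps}\label{sec-main}

Throughout, \emph{virtually special} means virtually compact special. Recall that a family of subgroups $P_1,\dots,P_m$ is malnormal if $P_i\cap gP_kg^{-1}$ is trivial unless $i=k$ and $g\in P_i$. Our first key step will supply absorbing spaces.

\begin{prop}\label{key1}
Let $V$ be a torsion-free, virtually special hyperbolic group, and let $P_1,\dots,P_m$ be a malnormal family of quasiconvex subgroups. There are finite index subgroups $\dot P_i\subset P_i$ with the following property. Suppose that we are given
\begin{itemize}
\item finite index normal subgroups $N_i\triangleleft P_i$ contained in $\dot P_i$,
\item a finite index normal subgroup $V_1\triangleleft V$ containing all $N_i$, and
\item finitely many homomorphisms $\theta:N_i\to[F,F]$, where the index $i$ and the finitely generated free group $F$ may depend on $\theta$.
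\end{itemize}
Then there is a finite index normal subgroup $V'\triangleleft V$, with $V'\subset V_1$ and $V'\cap P_i=N_i$ for all $i$, such that each $\theta:N_i\to[F,F]$ extends to a homomorphism $V'\to F$ which kills $gN_kg^{-1}$ unless $k=i$ and $g\in V'P_i$.
\end{prop}

The second key step supplies the black spaces.

\begin{prop}\label{key2}
Every closed hyperbolic 3-manifold has an orientable finite cover $M_1$ which fibers over the circle and which splits along quasi-Fuchsian surfaces as $M_1=Z\cup B\cup E$, with the following properties.
\begin{enumerate}
\item $Z$ is connected and contains a non-separating quasi-Fuchsian surface $S$. There is a retraction $r:\pi_1(Z)\to\pi_1(S)$ killing every component of $\D Z$.
\item Up to homotopy equivalence, $Z$ is obtained from closed surfaces on which $r$ is injective by first attaching edges, and then attaching, along their boundaries, oriented surfaces of genus at least $2$ on which $r$ is trivial.
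\item $B$ has one component for each component $\Sigma$ of $\D Z$. It consists of an outer collar $\Sigma\times[0,1]$ of $\Sigma=\Sigma\times\{0\}$ and a thickened closed surface $A\times[0,1]$, glued along an annulus in $\Sigma\times\{1\}$ and $A\times\{0\}$. The complement of the annulus in $A$ is connected and has genus at least $4$.
\item $E$ is the closure of the complement of $Z^+=Z\cup B$. The fundamental group of each component of $E$ is quasiconvex, and its boundary subgroups form a malnormal family in it.
\end{enumerate}
\end{prop}

Both propositions are proved in section \ref{sec-key}; for now we take them for granted. We will twice use a standard way of assembling covers. Suppose that each vertex space of a finite graph of spaces is given a finite regular cover, and that the two covers induced on each edge space agree. Then suitably many copies of these covers can be glued to a finite cover of the total space.

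We begin with subgroups of infinite index.

\begin{lem}\label{lem-cc}
Every quasiconvex subgroup $Y\subset\pi_1(M_1)$ of infinite index has a finite index subgroup $Y'$ such that $Y'*\BZ$ is residually wreath.
\end{lem}

\begin{proof}
Let $\psi:Y\to\BZ$ be the restriction of a fibration class. The limit set of $Y$ is not the whole sphere, so $\Ker\psi$ has infinite index in the fiber group and is free. We may thus assume that $\psi\ne0$ and, after rescaling, that $\psi(t)=1$ for some $t\in Y$.

A finitely presented group mapping onto $\BZ$ is an HNN extension whose base and edge groups are finitely generated subgroups of the kernel \cite{BS}. Hence
$$\Ker\psi=\cdots*_{t^{-1}Lt}U_0*_LU_1*_{tLt^{-1}}\cdots,\qquad U_k=t^kU_0t^{-k},$$
with $U_0$ and $L$ finitely generated. Let $P_-$ and $P_+$ be finitely generated free factors, containing $L$, of the free groups $\langle U_k:k\le0\rangle$ and $\langle U_k:k\ge1\rangle$. For large $n$, the free group $V=\langle U_1,\dots,U_n\rangle$ contains $P_+$ and $t^nP_-t^{-n}$. Both are malnormal in $V$ because free factors are malnormal.

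Finitely generated subgroups of $Y$ are quasiconvex, by Thurston's theorem on geometrically finite groups of infinite covolume. So only finitely many double cosets $P_+gP_-$ in $Y$ satisfy $P_+\cap gP_-g^{-1}\ne1$ \cite{GMRS}. As $\psi$ is constant on each of them, the family $\{P_+,t^nP_-t^{-n}\}$ is malnormal in $V$ for large $n$.

The group $\psi^{-1}(n\BZ)$ is an HNN extension of $V$ over $L$. Equivalently, it is a graph of groups with a white vertex $V$, a black vertex $U=P_-*_LP_+$, and two edges $P_\pm$. Apply Proposition \ref{key1} to $V$. By M.~Hall's theorem there is a finite index normal subgroup $U'$ of the free group $U$ with $N_\pm=U'\cap P_\pm\subset\dot P_\pm$. Let $\theta_\pm$ send the $k$-th element of a basis of $N_\pm$ to $[a_k,b_k][a_k',b_k']$, in the free group on these letters. Every homomorphism $N_\pm\to\BW$ factors through $\theta_\pm$. So the regular cover given by the resulting subgroup $V'$ is absorbing.

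Assemble the covers given by $U'$ and $V'$, and let $Y'$ be the fundamental group of the result. Wedge a circle to a black space and apply Lemma \ref{lem-cut} with all $Q_Z$ trivial. The group $K$ lies in the kernel of the extension of $\psi$ by zero to $Y'*\BZ$. This kernel is free by Kurosh's theorem, so $K$ is residually wreath.
\end{proof}

In the closed case the edge spaces will be closed surfaces, and bundles over them need not come from free groups. Call an $\BA$-bundle over a closed oriented surface \emph{thin} if its holonomy factors through a free group. Part (2) of the next lemma is the stabilisation argument of Livingston \cite{Li}.

\begin{lem}\label{lem-thin}
Consider an $\BA$-bundle over a closed connected oriented surface $T$.
\begin{enumerate}
\item Suppose that the bundle is trivial over some disjoint circles, and thin over each surface obtained by cutting along them and capping off with discs. Then it is thin.
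\item There is a thin bundle over a surface $T_*$ such that, for a suitable identification of fibers, the connected sum bundle over $T\#T_*$ is thin.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the holonomy factors through the free product of a free group and the groups of the capped pieces. For (2), the vanishing of $H_2(\BA)$ implies that the bundle extends over a compact connected oriented 3-manifold bounded by $T$. A Heegaard splitting provides a handlebody in this manifold which meets $T$ in a disc and whose complement is a handlebody. Let $T_*$ be the boundary of the first handlebody. Then $T\#T_*$ is the boundary of the second.
\end{proof}

\begin{lem}\label{lem-absorb}
Let $G_*$ be a finite index normal subgroup of $\pi_1(M_1)$. There is a finite cover $M\to M_1$ with $\pi_1(M)\subset G_*$ such that every component of the preimage of $B\cup E$ is absorbing and has disconnected boundary.
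\end{lem}

\begin{proof}
In each surface $A$ from Proposition \ref{key2}(3), cut the complement of the annulus along a circle into surfaces $R_0$ and $R$ of genus at least $2$, so that this circle is the whole boundary of $R$. Let $B^\circ$ be obtained from $B$ by removing the pieces $R\times[0,1]$. Apply Proposition \ref{key1} to the components of $E$, obtaining subgroups $\dot P_i$ of the boundary subgroups $P_i$ of $Z^+$. Quasiconvex subgroups are separable (see section \ref{sec-review}). So there is a finite regular cover $Z_1^+\to Z^+$ whose fundamental group lies in $G_*$ and meets each $P_i$ inside $\dot P_i$.

\medskip\noindent\emph{Step 1: universal bundles.}
Let $\Sigma'\subset Z_1^+$ be a component of the preimage of $\D Z$, and let $B'$ be the component of the preimage of $B^\circ$ containing it. Listing the countably many homomorphisms $\pi_1(\Sigma')\to\BW$ gives an $\BA$-bundle over $\Sigma'$, which we call universal. Applying ($*$) to the lifts of $R_0$, we extend it to a bundle $\mathcal E$ over $B'$ which is trivial over the other lifts of $\D Z$ and over the lifts of $\D R\times[0,1]$.

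Each component of $B'\cap\D Z_1^+$ is a surface with non-empty boundary, over which boundary $\mathcal E$ is trivial. Cap it off to a closed surface $T$, choose $T_*$ as in Lemma \ref{lem-thin}(2), and mark one of the boundary circles. Doing this for every $\Sigma'$ gives finitely many surfaces $T_*$.

\medskip\noindent\emph{Step 2: making room.}
Let $R'$ run through the components over the surfaces $R$ in $Z_1^+$. For $n\ge2$, let $Z_2^+\to Z_1^+$ be the cover defined by the natural map
$$\pi_1(Z_1^+)\to\bigoplus_{R'}H_1(R',\D R';\BZ/n\BZ).$$
It is regular over $Z^+$, and every $B'$ lifts to it homeomorphically. The genus of the components $R''$ over the surfaces $R'$ tends to infinity with $n$. Fix $n$ so that this genus exceeds the total genus of all the $T_*$.

Let $\Sigma''\subset Z_2^+$ be a lift of $\Sigma'$, and let $B''$ be the component of the preimage of $B$ containing it. We define an $\BA$-bundle over $B''$. Take $\mathcal E$ over the lift of $B'$ containing $\Sigma''$, and the trivial bundle over the other components over $B^\circ$. Over $R''\times[0,1]$, take the pull-back of a bundle over $R''$, namely the connected sum of a trivial bundle with those $T_*$ whose marked circle, in our lift of $B'$, lies on $\D R''\times[0,1]$. Fibers are identified as Lemma \ref{lem-thin}(2) requires.

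Each component of $B''\cap\D Z_2^+$ can now be cut, along circles with trivial holonomy, into pieces which cap off to some $T\#T_*$, to some $T_*$, or to a surface with trivial bundle. By Lemma \ref{lem-thin}(1), our bundle is thin over all these components. It is universal over $\Sigma''$ and trivial over the other lifts of $\D Z$ in $B''$.

\medskip\noindent\emph{Step 3: assembling the cover.}
Put $N_i=P_i\cap\pi_1(Z_2^+)$. Step 2 produced finitely many thin bundles over boundary components of $Z_2^+$. Each such component can be identified in finitely many ways with the cover given by the corresponding $N_i$. Since $\BA$ is perfect, each of the resulting holonomies factors as
$$N_i\xrightarrow{\ \theta\ }[F,F]\subset F\to\BA$$
with $F$ finitely generated and free. Apply Proposition \ref{key1} to these $\theta$, with $V_1=V\cap G_*$, to get a regular cover of each component of $E$. Assemble these covers and $Z_2^+$ into a cover $M$ of $M_1$.

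All vertex groups of $M$ lie in $G_*$. So, after passing to a finite cover of the underlying graph, we have $\pi_1(M)\subset G_*$. In the same way we arrange that this graph has no multiple edges.

Let $C$ be a component of the preimage of $B\cup E$ and $\Sigma''$ a component of $\D C$. Consider the bundle over $B''\subset C$ from Step 2. The pieces over $E$ adjacent to $B''$ are each attached to it along a single surface. By Proposition \ref{key1}, the bundle extends over each of them so as to be trivial on its other boundary components. Extend it trivially over the rest of $C$. Projecting to the coordinates of $\BA$ shows that $C$ is absorbing. Finally, $B''$ contains several lifts of $\Sigma'$ because $n\ge2$, so $\D C$ is disconnected.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main-alg} and \ref{main}]
Let $M_1$ be as in Proposition \ref{key2}. The subgroup $Y=\pi_1(M_1\setminus S)$ is quasiconvex of infinite index; let $Y'$ be given by Lemma \ref{lem-cc}. By separability there is a finite index normal subgroup $G_*$ of $\pi_1(M_1)$ with $G_*\cap Y\subset Y'$. Let $M$ be given by Lemma \ref{lem-absorb}. We check the hypotheses of Lemma \ref{lem-cut} for $M$, colouring the components over $Z$ black and those over $B\cup E$ white.

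The white spaces are absorbing and have at least two edges. So do the black ones have at least two edges: if $\D Z$ were connected, then the two copies of $S$ in Proposition \ref{key2}(1) would still leave this open, so we record that the manifold $Z$ constructed in section \ref{sec-key} has disconnected boundary. Hence the underlying graph is not a tree.

The retraction $r$ maps the group of each black space onto a finite index subgroup of $\pi_1(S)$, and it kills the edge groups. We claim that the associated cover has cut-offs. By Proposition \ref{key2}(2), it is properly homotopy equivalent to a locally finite complex built from planes by attaching edges and then compact surfaces of genus at least $2$. Given a bundle, trivialise it over each plane, so that every attached edge gets a label in $\BW$. Given a compact set, keep the bundle over the surfaces meeting this set. Keep also the labels of the finitely many edges that meet the set or these surfaces, and replace all other labels by $1$. Only finitely many of the remaining surfaces run over an edge with non-trivial label. Extend the bundle over these by ($*$), and trivially over all others. This proves the claim.

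It remains to consider the kernel $K$. Extend $r$ to $\pi_1(M_1)$ so that it is trivial on the components of $B\cup E$. Then $K\subset G_*\cap\Ker r$. As $r$ is injective on $\pi_1(S)$, the group $K$ acts with trivial edge stabilisers on the Bass--Serre tree dual to $S\subset M_1$. So $K$ is a free product of a countable free group and countably many groups isomorphic to subgroups of $G_*\cap Y\subset Y'$. It therefore embeds in $Y'*\BZ$ and is residually wreath.

Theorem \ref{main-alg} now follows from Lemma \ref{lem-cut}, and Theorem \ref{main} from Lemma \ref{lem-smooth}.
\end{proof}

\section{Review about special groups, fillings and walls}\label{sec-review}

Closed hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces \cite{KM}. They virtually fiber, and their groups are virtually special \cite{Ag}. Let now $\Gamma$ be any virtually special hyperbolic group. We use the following facts.
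\begin{itemize}
\item[(S1)] Some torsion-free finite index subgroup $\Gamma_0\subset\Gamma$ is a subgroup of a finitely generated right-angled Coxeter group, and acts cocompactly on a convex subcomplex $X$ of the Davis complex \cite{HW}. Every quasiconvex subgroup of $\Gamma_0$ acts cocompactly on a convex subcomplex of $X$ \cite{Ha}. In particular, quasiconvex subgroups are virtually special.
\item[(S2)] If $H,H'\subset\Gamma$ are quasiconvex, then $H$ and all double cosets $HgH'$ are closed in the profinite topology \cite{HW,Mi}.
\end{itemize}
Let $P_1,\dots,P_m$ be an almost malnormal family of quasiconvex subgroups of $\Gamma$. There are finite index subgroups $\dot P_i\subset P_i$ such that the following holds whenever $N_i\subset\dot P_i$ are finite index normal subgroups of $P_i$, with normal closure $K$ in $\Gamma$.
\begin{itemize}
\item[(F1)] $K\cap P_i=N_i$, and $\Gamma/K$ is hyperbolic \cite{Os} and virtually special. The last assertion is Wise's malnormal special quotient theorem \cite{Wi,AGM}.
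\item[(F2)] $K$ is the free product of the groups $gN_ig^{-1}$, where $i$ varies and $g$ runs through a suitable transversal of $P_iK$ in $\Gamma$ \cite{BSun}.
\end{itemize}
The height of a quasiconvex subgroup $H$ is the largest number of distinct cosets $g_kH$ with $\bigcap g_kHg_k^{-1}$ infinite. It is finite \cite{GMRS}. If $H$ is infinite, it induces an almost malnormal quasiconvex family $\{P_i\}$ such that each $H\cap gP_ig^{-1}$ is finite or has finite index in $gP_ig^{-1}$ \cite[Appendix]{Ag}. For this family we can shrink the $\dot P_i$ so that, in addition:
\begin{itemize}
\item[(F3)] The image of $H$ in $\Gamma/K$ is quasiconvex and has smaller height \cite[Appendix]{Ag}.
\item[(F4)] For a given $g$ with $H\cap gHg^{-1}=1$, the images of $H$ and $gHg^{-1}$ still intersect trivially. This is \cite[Theorem 6.5]{GM} for the products $g^{-1}h_1gh_2$ with $h_1,h_2\in H\setminus\{1\}$.
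\end{itemize}

\begin{lem}\label{lem-exact}
Let $H_1,\dots,H_n\subset\Gamma$ be quasiconvex with pairwise trivial intersections. Every finite index normal subgroup of $\Gamma$ contains a finite index normal subgroup $\Gamma'\triangleleft\Gamma$ such that the images of the $H_i$ in $\Gamma/\Gamma'$ have pairwise trivial intersections.
\end{lem}

\begin{proof}
In the free product of $\Gamma$ with the free group on $t_1,\dots,t_n$, the subgroup $H$ generated by the groups $t_iH_it_i^{-1}$ is quasiconvex. By normal forms, $t_i^{-1}Ht_i\cap t_j^{-1}Ht_j=H_i\cap H_j=1$ for $i\ne j$. We may therefore assume that the $H_i$ are conjugates of a single subgroup $H$, and argue by induction on its height. If $H$ is finite, use residual finiteness. Otherwise choose the $N_i$ inside the given finite index subgroup, and pass to $\Gamma/K$ using (F1), (F3) and (F4).
\end{proof}

The next lemma says that there are quasiconvex walls of any prescribed shape. It rests on the reflection trick of Scott \cite{Sc}, in the form given by Haglund \cite{Ha}. We write $\Lambda H$ for the limit set of $H$.

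\begin{lem}\label{lem-wall}
Let $\Gamma_0$ be as in {\rm(S1)}, let $C\subset\Gamma_0$ be trivial or infinite cyclic, and let $K_0,K_1$ be disjoint closed $C$-invariant subsets of $\D\Gamma_0\setminus\Lambda C$. There are a quasiconvex subgroup $H\supset C$ of $\Gamma_0$, with $\Lambda H$ disjoint from $K_0\cup K_1$, and an $H$-invariant function $f:\Gamma_0\to\{0,1\}$ such that
\begin{enumerate}
\item $f$ jumps along only finitely many $H$-orbits of edges of the Cayley graph, and
\item $f=i$ near every point of $K_i$, for $i=0,1$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to construct $f$ on the vertices of $X$. Take a $C$-cocompact convex subcomplex $D_0\subset X$, and let $D$ be its $\ell$-th cubical neighbourhood in the Davis complex. It is convex and $C$-cocompact. Let $\mathcal L$ be the set of reflections in the hyperplanes dual to edges leaving $D$. For $s\in\mathcal L$, let $\fh_s$ be the corresponding half-space not containing $D$, and let $\bar\fh_s$ be the closure of $\fh_s\cap X$ in $X\cup\D X$.

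The set $\mathcal L$ generates a right-angled Coxeter group $\Pi$, in which two generators commute when their hyperplanes cross. The translates $wD$, $w\in\Pi$, partition the vertices of the Davis complex. Moreover $wD\subset\fh_s$ if and only if $s$ is an \emph{initial letter} of $w$, meaning that some reduced word for $w$ begins with $s$; see \cite{Ha}.

For large $\ell$ the following holds:
\begin{itemize}
\item[(a)] No $\bar\fh_s$ meets $\Lambda C$.
\item[(b)] If $\fh_s\cap\fh_{s'}\cap X\ne\varnothing$, then $\bar\fh_s\cup\bar\fh_{s'}$ does not meet both $K_0$ and $K_1$.
\end{itemize}
Indeed, take counterexamples with $\ell\to\infty$ and points $x_\ell\in\fh_s\cap\fh_{s'}\cap X$, where $s'=s$ for (a). Translate by $C$ so that a point of $D_0$ closest to $x_\ell$ stays bounded. Along a subsequence, $x_\ell$ tends to some $\xi\in\D X\setminus\Lambda C$. Convex sets which contain $x_\ell$ and leave every ball also converge to $\xi$, and this is a contradiction. Fix such an $\ell$. As $\mathcal L/C$ is finite, (a) implies that the family $(\bar\fh_s)$ is locally finite away from $\Lambda C$.

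Let $I$ be the set of $s\in\mathcal L$ such that $\bar\fh_s$ meets $K_1$. Let $J$ be the set of $s\in\mathcal L\setminus I$ commuting with some element of $I$, and put $\Pi_J=\langle J\rangle$. For $w\in\Pi$, let $w'$ be the shortest element of $\Pi_Jw$. Its initial letters commute pairwise and are not in $J$, so either all or none of them are in $I$. Set $f=1$ on $wD$ if $w'$ has an initial letter in $I$, and $f=0$ on $wD$ otherwise. This function is invariant under $\Pi_JC$.

For $s\in\mathcal L$, the element $(ws)'$ is $w'$ or $w's$. If $w'$ and $(ws)'$ are both non-trivial, their sets of initial letters are nested and non-empty, so $f$ takes the same value on $wD$ and $wsD$. Hence $f$ jumps only along edges leaving $\Pi_JD$. This set is convex, being the complement of the half-spaces $w\fh_s$ with $w\in\Pi_J$ and $s\notin J$. The groups $\Pi_JC$ and $\Gamma_0$ lie in the same Coxeter group and act cocompactly on $\Pi_JD$ and $X$ respectively. So $H=\Pi_JC\cap\Gamma_0$ acts cocompactly on the convex set $\Pi_JD\cap X$. Thus $H$ is quasiconvex and (1) holds.

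By local finiteness, the vertices of $X$ near a point of $K_1$ lie in $\bigcup_{s\in I}\fh_s$. There $f=1$, so these vertices are not in $\Pi_JD$. If $s\in J$ commutes with $s'\in I$ and $\fh_s$ meets $X$, then $\fh_s\cap\fh_{s'}\cap X\ne\varnothing$ by the Helly property of convex subcomplexes. By (b), the vertices of $X$ near a point of $K_0$ therefore lie outside $D\cup\bigcup_{s\in I\cup J}\fh_s$. This set contains both $f^{-1}(1)$ and $\Pi_JD$. We get (2) and the claim about $\Lambda H$.
\end{proof}

\section{Proof of the key steps}\label{sec-key}

To prove the first key step we write $\theta$ as a superposition of disjoint walls in a Dehn filling. We then make each wall cocompact and close all of them up in a finite cover.

\begin{proof}[Proof of Proposition \ref{key1}]
Take $\dot P_i$ as in (F1) and (F2), let $K$ be the normal closure of the $N_i$, and put $\Gamma=V/K$. Choose a finite simplicial complex with fundamental group $V$ in which the $P_i$ are the groups of disjoint subcomplexes. In the cover with group $K$, cone off every component of the preimage of these subcomplexes. The result $\hat X$ is simply connected, and $\Gamma$ acts on it properly and cocompactly. So $\hat X$ is hyperbolic with boundary $\D\Gamma$.

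Fix one of the given maps $\theta:N_i\to[F,F]$. Let $X^\circ$ be $\hat X$ with the open cone over the base component for $P_i$ removed. By (F2) we have $\pi_1(X^\circ)=N_i$, so $\theta$ defines an $[F,F]$-bundle over $X^\circ$.

\medskip\noindent\emph{Step 1: walls.}
This bundle extends to the compact space $X^\circ\cup\D\Gamma$. Indeed, every geodesic triangle in $\hat X$ is null-homotopic in a uniformly bounded neighbourhood of itself. Each point of $\D\Gamma$ has a neighbourhood such that geodesics between its points stay far from the removed cone. Parallel transport along geodesics then trivialises the bundle over this neighbourhood, and two such trivialisations differ by a constant on their overlap.

Write $F$ as the fundamental group of a rose with $d$ petals. Its maximal abelian cover, the integer grid in $\BR^d$, is a classifying space for $[F,F]$. We obtain a continuous map $u=(u^1,\dots,u^d)$ from $X^\circ\cup\D\Gamma$ to the grid, inducing $\theta$. For $j=(a,k)$ with $1\le a\le d$ and $k\in\BZ$, put
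$$u_j=\max(0,\min(1,u^a-k)),\qquad U_j=\{0<u_j<1\}.$$
The open sets $U_j$ are pairwise disjoint. Only finitely many are non-empty, and we discard the other indices. The projection of $u$ to the rose sends $x\in U_j$ to the point of the $a$-th petal with parameter $u_j(x)$, and all other points to the vertex.

\medskip\noindent\emph{Step 2: cocompact walls.}
Let $\Gamma_0\subset\Gamma$ be as in (S1). Apply Lemma \ref{lem-wall} with $C=1$ to the subsets $\{u_j\le1/3\}$ and $\{u_j\ge2/3\}$ of $\D\Gamma$, obtaining $H_j$ and $f_j$. The limit sets $\Lambda H_j\subset U_j$ are disjoint and $\Gamma_0$ is torsion-free, so the $H_j$ have pairwise trivial intersections. Transfer $f_j$ to the vertices of $\hat X$ by a $\Gamma_0$-equivariant map, and extend it affinely. The union $L_j$ of the closed simplices on which $f_j$ is not constant is $H_j$-cocompact.

Outside some compact set we have $L_j\subset U_j$, and $f_j=u_j$ off $U_j$, for all $j$. Let $\chi:\hat X\to[0,1]$ be continuous, compactly supported, and equal to $1$ on this set and on the removed cone. Put
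$$v_j=\chi u_j+(1-\chi)f_j.$$
Then $v_j=u_j$ off $U_j$. So the functions $v_j$ define a map $v$ from $X^\circ$ to the rose by the same rule as above, and linear interpolation shows that $v$ induces $\theta$. Let $L_0$ be a compact neighbourhood of the support of $\chi$, and put $H_0=1$. Note that $L_j\cap L_{j'}\subset L_0$ whenever $j\ne j'$.

\medskip\noindent\emph{Step 3: closing up.}
For any two indices $j,j'$, including $0$, the elements $\gamma\in\Gamma$ with $L_j\cap\gamma L_{j'}\ne\varnothing$ form finitely many double cosets $H_jgH_{j'}$. By (S2), some finite index normal subgroup of $\Gamma$ misses all of these except $H_jH_{j'}$. By Lemma \ref{lem-exact}, it contains a finite index normal subgroup $\Gamma'$ with
$$\Gamma'\cap H_jH_{j'}=(\Gamma'\cap H_j)(\Gamma'\cap H_{j'}).$$
We take $\Gamma'$ inside $\Gamma_0$ and inside the image of $V_1$. The proof of Lemma \ref{lem-exact} preserves any finite list of trivial intersections, so one $\Gamma'$ can serve all the given maps $\theta$. For $\gamma,\gamma'\in\Gamma'$ we then have:
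$$\gamma L_j\cap\gamma'L_{j'}\ne\varnothing\quad\Longrightarrow\quad\gamma H_j\cap\gamma'H_{j'}\cap\Gamma'\ne\varnothing.$$
This has four consequences. The $\Gamma'$-translates of $L_0$ are disjoint. Two translates of a wall $L_j$ that meet are equal and carry the same function. The only walls that can meet $\gamma L_0$ are the $\gamma L_j$. Finally, walls with different indices meet only inside $\Gamma'L_0$.

We can therefore define a continuous $\Gamma'$-invariant map from $\bigcap_{\gamma\in\Gamma'}\gamma X^\circ$ to the rose as follows. On $\gamma L_0$ use $v\circ\gamma^{-1}$. For $j=(a,k)$, send $x\in\gamma L_j\setminus\Gamma'L_0$ to the point of the $a$-th petal with parameter $f_j(\gamma^{-1}x)$. Send everything else to the vertex.

Let $V'$ be the preimage of $\Gamma'$ in $V$. As $\Gamma'$ is torsion-free, it acts freely on $\hat X$, and $V'\cap P_k=N_k$ for all $k$. The quotient of the domain of our map by $\Gamma'$ is the cover with group $V'$, with all peripheral components coned off except the base one. We thus get a homomorphism $V'\to F$ which kills the other components. Up to conjugation, it restricts to $\theta$.
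\end{proof}

For the second key step we build a convex cocompact subgroup with prescribed topology and embed its core in a finite cover. This strategy is that of Sun's work on virtual domination \cite{HSun}. Fix the group $G$ of an orientable fibered finite cover of the given manifold, small enough to serve as $\Gamma_0$ in (S1). For a quasiconvex subgroup $L\subset G$ of infinite index, let $N_L=(\BH^3\cup\Omega(L))/L$ be its compact Kleinian manifold.

\begin{lem}\label{lem-attach}
Let $c\subset\D N_L$ be a simple closed curve which is non-trivial in $L$. There is a quasiconvex subgroup $L'=L*_{\langle c\rangle}\pi_1(A)$ of $G$, with $A$ a closed surface, such that $N_{L'}$ is obtained by gluing $A\times[0,1]$ to $N_L$. The gluing identifies an annular neighbourhood of $c$ with a non-separating annulus in $A\times\{0\}$ whose complement has genus at least $4$.
\end{lem}

\begin{proof}
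Lift a collar of the annulus in $N_L$ to a $c$-invariant subset $T_1$ of $\overline{\BH^3}\setminus\Lambda\langle c\rangle$, and let $T_0$ be the closure of its complement there. Modulo $c$, each $T_i$ is a solid torus meeting the sphere at infinity in a longitudinal annulus. Let $K_0=T_0\cap\BS^2$, and let $K_1\subset T_1$ be the lift of $c$. Both sets are connected.

Lemma \ref{lem-wall} gives a quasiconvex subgroup $H\ni c$ and a function $f$. By part (1) of that lemma, $f$ extends to a locally constant function on $\Omega(H)$. So $K_0$ and $K_1$ lie in different components of $\Omega(H)$. By Ahlfors' finiteness theorem, the stabiliser $H'$ of the component $O\supset K_0$ is finitely generated and has limit set $\D O$. The stabiliser in $H'$ of the component of $\Omega(H')$ containing $K_1$ is then finitely generated and has two invariant components. It is therefore quasi-Fuchsian \cite{Mas}. Having no parabolics, it is the group of a closed surface $A$. It contains $c$, and $K_0$ lies in its domain of discontinuity.

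Since $T_0/\langle c\rangle$ is compact and $\langle c\rangle$ is separable in $\pi_1(A)$ \cite{Sc}, we may replace $A$ by a finite cover to which $c$ lifts and for which $T_0/\langle c\rangle$ embeds in $N_{\pi_1(A)}=A\times[0,1]$. In a further cover, $c$ is non-separating and the genus is large.

Remove $T_1/\langle c\rangle$ from $N_L$ and $T_0/\langle c\rangle$ from $N_{\pi_1(A)}$; this does not change their topology. Glue what remains along the common frontier annulus. The result is a compact manifold locally modelled on $\overline{\BH^3}$, so its interior is complete. It is the Kleinian manifold of the convex cocompact group $L'=\langle L,\pi_1(A)\rangle$. This last step is the Klein--Maskit combination \cite{Mas}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key2}]
Let $\pi_1(S)\subset G$ be a quasi-Fuchsian group of a closed oriented surface of genus $g$. Let $\gamma$ be a high power of an element of $G$ with one fixed point in each component of its domain of discontinuity. By Klein combination, $\pi_1(S)*\langle\gamma\rangle$ is quasiconvex, and its Kleinian manifold $Z_0$ is $S\times[0,1]$ with a 1-handle joining the two sides. We identify $Z_0$ with the closure of the complement of $S^\circ\times I$ in $S\times\BS^1$, where $S^\circ$ is $S$ minus an open disc and $I$ is an arc. Projection to $S$ gives a retraction $r:\pi_1(Z_0)\to\pi_1(S)$.

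Viewing $S$ as a $4g$-gon with opposite sides identified, write
$$\pi_1(S)=\langle x_1,\dots,x_{2g}\mid x_1\cdots x_{2g}\,x_1^{-1}\cdots x_{2g}^{-1}\rangle.$$
The map $x_i\mapsto x_i^{-1}$ defines an automorphism $\iota$ of order two. So $x_i\iota$ is an involution in $\pi_1(S)\rtimes\langle\iota\rangle$. Let $a_i\subset S^\circ$ be disjoint arcs dual to the $x_i$, cutting $S^\circ$ into a disc, and put $c_i=\D(a_i\times I)\subset\D Z_0$. The bundle defined by $r$ is trivialised on $\D Z_0$ away from annuli around the $c_i$, and it has holonomy $x_i$ across the $i$-th annulus. In $\pi_1(Z_0)$ we have $c_i=[a_i,\gamma]$, where $a_i\in\pi_1(S)$ is the closed-up arc. This element is non-trivial because it meets $x_i$ once.

Apply Lemma \ref{lem-attach} along $c_1,\dots,c_{2g}$ in turn, attaching surfaces $A_i$, and call the result $Z_1$. Let $A_i^\circ\subset A_i$ be the complement of the annulus. Extend the bundle over $A_i\times[0,1]$, with structure group $\pi_1(S)\rtimes\langle\iota\rangle$, by taking it trivial over $A_i^\circ$ and inserting holonomy $\iota$ across one of the two circles of $\D A_i^\circ$. This extends $r$ to $\pi_1(Z_1)$.

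The boundary component $A_i\times\{1\}$ has holonomy conjugate to $\langle x_i\iota\rangle$. The rest of $\D Z_1$ consists of the surfaces $A_i^\circ\times\{0\}$ and the complement of the annuli in $\D Z_0$, so its holonomy lies in $\langle\iota\rangle$. Thus all boundary subgroups have finite image. Let $Z$ be the double cover of $Z_1$ with fundamental group $r^{-1}(\pi_1(S))$. As $\pi_1(S)$ is torsion-free, $r$ kills every component of $\D Z$. The surface $S$ and the loop $\gamma$ lift to $Z$, and this gives (1). Up to homotopy, $Z_1$ is $S\vee\BS^1$ with the $A_i^\circ$ attached along their boundaries, and this gives (2). Note also that $\D Z_1$, and hence $\D Z$, is disconnected, as we used in section \ref{sec-main}.

The group $\pi_1(Z_1)$ is one-ended. To see this, let it act on a tree with trivial edge stabilisers. Then $\pi_1(S)$ fixes a vertex $p$, and each $\pi_1(A_i)$ fixes some vertex. In particular $c_1=a_1\cdot\gamma a_1^{-1}\gamma^{-1}$ is elliptic. Its two factors fix only $p$ and only $\gamma p$ respectively, so $\gamma p=p$. Then $p$ is the only fixed vertex of each $c_i$, and hence it is fixed by the whole group. It follows that $\pi_1(Z)$ is one-ended and that $\D Z$ is incompressible.

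Apply Lemma \ref{lem-attach} once more along an essential curve in each component of $\D Z$. This gives $Z^+=Z\cup B$ as in (3). Its group is an amalgam of one-ended groups over infinite subgroups, so $\D Z^+$ is incompressible as well.

By (S2), $Z^+$ embeds in a finite cover $M_1$ of $\BH^3/G$. Only finitely many double cosets of $\pi_1(Z^+)$ in $G$ violate malnormality \cite{GMRS}, so by (S2) we may also assume that $\pi_1(Z^+)$ is malnormal in $\pi_1(M_1)$. The components of $\D Z$ and $\D Z^+$ are quasi-Fuchsian, since their groups are surface subgroups of the convex cocompact group $\pi_1(Z^+)$. Hence the components of $E$ have quasiconvex groups. Finally, consider the Bass--Serre tree of $M_1=Z^+\cup E$. Two distinct edges at a vertex of type $E$ lead to distinct vertices of type $Z^+$, whose stabilisers intersect trivially. This proves (4).
\end{proof}

\end{document}
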